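\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
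\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Oh}{\mathscr{O}}

\title[Vortices in the surface sheath]{Vortices in the surface sheath of a three-dimensional superconductor, up to the third critical field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizers, and more generally stable solutions, of the three-dimensional Ginzburg--Landau model in fields so strong that superconductivity survives only near a part of the boundary. We prove that the order parameter has vortices on this part. At all scales larger than the magnetic length, their signed density is the normal component of the field divided by $2\pi$. For applied fields with a non-degenerate transverse boundary well, this holds uniformly up to a distance $C/\kappa$ from the third critical field. In that regime we also determine the size of the order parameter and the number of vortices.
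\end{abstract}

\maketitle

\section{Motivation and main results}

\subsection{The functional and its vortices}
Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary, oriented by the outward normal $\n$. We fix $\F\in\mathscr{C}^\infty(\R^3,\R^3)$ such that $\B=\nabla\times\F$ has no zero in $\overline\Omega$. For $\kappa,H>0$, the Ginzburg--Landau functional is
\[
\mathcal{G}(\psi,\A)=\int_\Omega\Big(|(-i\nabla-\kappa H\A)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}{2}|\psi|^4\Big)\dd x+(\kappa H)^2\int_{\R^3}|\nabla\times\A-\B|^2\dd x\,,
\]
where $\psi\in H^1(\Omega,\C)$ and $\A-\F\in\dot H^1(\R^3,\R^3)$ is divergence free. Its critical points solve
\begin{equation}\label{eq.GL}
\begin{gathered}
(-i\nabla-\kappa H\A)^2\psi=\kappa^2(1-|\psi|^2)\psi\ \text{ in }\Omega\,,\qquad \n\cdot(-i\nabla-\kappa H\A)\psi=0\ \text{ on }\partial\Omega\,,\\
-\Delta(\A-\F)=(\kappa H)^{-1}\Re\big(\overline\psi(-i\nabla-\kappa H\A)\psi\big)\mathbf{1}_\Omega\ \text{ in }\R^3\,.
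\end{gathered}
\end{equation}
The maximum principle gives $|\psi|\leq1$, see \cite{FH09}. A solution is called \emph{stable} if the second variation of $\mathcal{G}$ with respect to $\psi$ is non-negative. Local and global minimizers are stable. We are interested in the limit $\kappa\to+\infty$, and we write
\[
\hbar=(\kappa H)^{-\frac12}\,,\qquad b=\kappa/H\,.
\]
The number $\hbar$ is the magnetic length. Geodesic discs of $\partial\Omega$ are denoted by $D(x,\rho)$.

\begin{definition}
Let $Z=\{x\in\partial\Omega:\psi(x)=0\}$. The \emph{superfluid velocity} is the $1$-form $v=\Im(\dd\psi/\psi)-\kappa H\A\cdot\dd x$ on $\partial\Omega\setminus Z$. On any open subset of $\partial\Omega$ where $Z$ has measure zero and $v$ is locally integrable, the \emph{vorticity} is the distribution
\[
\langle\mu,f\rangle=-\frac1{2\pi}\int_{\partial\Omega}\dd f\wedge\Im\frac{\dd\psi}{\psi}\,.
\]
\end{definition}
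Away from $Z$, the form $\Im(\dd\psi/\psi)$ is locally the differential of the phase. Hence $\mu$ is supported in $Z$. Near an isolated zero $a$, the Stokes formula gives $\mu=\deg(\psi|_{\partial\Omega},a)\,\delta_a$. Thus $\mu$ counts the vortices with their degrees.

\subsection{The half-space model}
For $x\in\partial\Omega$, let $\theta(x)\in[0,\frac\pi2]$ be the angle between $\B(x)$ and the tangent plane. Set $B_\parallel=\|\B\|\cos\theta$ and $B_\perp=\|\B\|\sin\theta=|\B\cdot\n|$. On $\R^3_+=\{(r,s,t):t>0\}$, consider the Neumann realization of
\[
\Lf_x=(D_r-B_\parallel(x)t+B_\perp(x)s)^2+D_s^2+D_t^2\,,\qquad D=-i\partial\,.
\]
The bottom of its spectrum is
\[
\beta(x)=\|\B(x)\|\,\mathbf{e}(\theta(x))\,.
\]
Here $\mathbf{e}$ is continuous, increases from $\Theta_0\simeq0.59$ to $1$, and is analytic on $(0,\frac\pi2)$, see \cite{LP00,HM02}. We let $\beta_{\min}=\min_{\partial\Omega}\beta$ and $B_{\min}=\min_{\overline\Omega}\|\B\|$. For $\beta_{\min}<b<B_{\min}$, the sample is between its second and third critical fields. Superconductivity is then confined to a sheath of thickness $\hbar$ along $\{\beta<b\}$.

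\subsection{Context, earlier work and main theorems}
Kulik \cite{Kulik} predicted that a field oblique to the boundary crosses the sheath through an array of vortices. The rigorous results closest to this prediction are the following.
\begin{enumerate}[---]
\item In two dimensions the sheath has no vortices. This is a consequence of a conjecture of Pan, proved by Correggi and Rougerie \cite{CR16}.
\item In three dimensions, the location of the sheath was studied in \cite{LP00,Pan04,Almog04}. For uniform fields, Fournais, Kachmar and Persson \cite{FKP13} found its energy to leading order.
\item Fournais, Miqueu and Pan \cite{FMP19} constructed states with lattice properties for the half-space model. These suggest a vortex structure, but do not describe the zeros of minimizers in a sample.
\item The vortex analysis of Sandier and Serfaty \cite{SS07} requires $H\ll\kappa$. When $H$ is comparable to $\kappa$, the cores are as large as their mutual distances and energy estimates no longer isolate them, see the discussion in \cite{HK16}.
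\end{enumerate}
To our knowledge, the existence and the density of vortices in the sheath of a three-dimensional sample have remained open. The first theorem settles both when $b$ stays away from $\beta_{\min}$, with no geometric assumption.

\begin{theorem}\label{thm.sheath}
Let $b_1,\delta>0$. There exist $C,\kappa_0>0$ such that, for $\kappa\geq\kappa_0$ and $b\leq b_1$, every stable solution has the following properties on $\Sigma=\{x\in\partial\Omega:\beta(x)\leq b-\delta\}$.
\begin{enumerate}[\rm(i)]
\item For all $x\in\Sigma$, the set $Z\cap D(x,\hbar)$ has measure zero and $\int_{D(x,\hbar)}|v|\,\dd\sigma\leq C\hbar$.
\item For all $f\in\mathscr{C}^\infty(\partial\Omega)$ supported in $\Sigma$,
\[
\Big|\langle\mu,f\rangle-\frac{\kappa H}{2\pi}\int_{\partial\Omega}f\,\B\cdot\n\,\dd\sigma\Big|\leq\frac{C}{\hbar}\,\|f\|_{\mathscr{C}^1}\,|S_f|\,,
\]
where $S_f$ is the $\hbar$-neighborhood of $\operatorname{supp}f$ in $\partial\Omega$.
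\item If $x\in\Sigma$ and $|\B(x)\cdot\n(x)|\geq\delta$, then $\psi$ has a zero in $D(x,C\hbar)$.
\end{enumerate}
\end{theorem}

For a bump function on a disc of radius $R\hbar$, the main term in (ii) is of order $R^2$ and the error is $\Oh(R)$. On the complementary region $\{\beta\geq b\}$, $\psi$ tends uniformly to $0$ (see Proposition \ref{prop.blow} and Lemma \ref{lem.Liouville}).

For a uniform unit field, $\theta$ takes all values in $[0,\frac\pi2]$. So in every smooth sample, and for every fixed $b\in(\Theta_0,1)$, minimizers have at least $c\kappa^2$ zeros in the sheath. In the unit ball, the northern half of the superconducting band carries, in the weak sense of (ii), the total degree $(\frac12+o(1))\kappa H\sin^2\theta_b$, where $\mathbf{e}(\theta_b)=b$.

The situation is more delicate near the third critical field, where $\psi$ tends to $0$ and the sheath shrinks. We treat this regime in the setting of \cite{R10,AAHR}.

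\begin{assumption}\label{hyp}
We have $\beta_{\min}<B_{\min}$. The value $\beta_{\min}$ is attained at a single point $x_0$, where $\B\cdot\n\neq0$ and the Hessian of $\beta$ is positive definite.
\end{assumption}

Let $\lambda_n(\tau)$ be the Neumann eigenvalues of $(-i\nabla-\tau\F)^2$ in $\Omega$. Under Assumption \ref{hyp}, Aafarani, Abou Alfa, H\'erau and Raymond \cite[Theorem 1.4]{AAHR} proved that, for fixed $n$ and $\tau\to+\infty$,
\begin{equation}\label{eq.AAHR}
\lambda_n(\tau)=\beta_{\min}\tau+C_0\tau^{\frac12}+d_0\big(n-\tfrac12\big)+C_1+o(1)\,,\qquad d_0=\frac{\sqrt{\det\mathrm{Hess}_{x_0}\beta}}{B_\perp(x_0)}\,.
\end{equation}
The normal state $(0,\F)$ is stable exactly when $\lambda_1(\kappa H)\geq\kappa^2$. Let $H_{C_3}$ be the largest $H$ for which equality holds. We measure the distance to this threshold by
\[
\Lambda=\kappa^2-\lambda_1(\kappa H)\,,\qquad\varepsilon=\hbar^2\Lambda\,.
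\]
Our main result is the following.

\begin{theorem}\label{thm.main}
Under Assumption \ref{hyp}, let $b_1>0$ and $\delta\in(0,1)$. There exist $C,\kappa_0,\Lambda_0>0$ such that, for $\kappa\geq\kappa_0$, $b\leq b_1$ and $\Lambda\geq\Lambda_0$, every stable solution satisfies
\begin{equation}\label{eq.size}
C^{-1}\varepsilon\leq\|\psi\|_\infty^2\leq C\varepsilon\,,
\end{equation}
and has properties {\rm(i)--(iii)} on $\Sigma=\{x\in\partial\Omega:\beta(x)-\beta_{\min}\leq(1-\delta)\varepsilon\}$.
\end{theorem}

By \eqref{eq.AAHR}, the condition $\Lambda\geq\Lambda_0$ holds as soon as $\kappa/b_1\leq H\leq H_{C_3}-C'/\kappa$, with $C'$ large. This is the whole range in which a density makes sense: for bounded $\Lambda$, the spot $\Sigma$ carries a bounded number of flux quanta.

\begin{corollary}\label{cor.count}
Under Assumption \ref{hyp}, consider stable solutions with $\Lambda\to+\infty$ and $\varepsilon\to0$. Then $|\psi|^2=o(\varepsilon)$ uniformly on $\{\beta-\beta_{\min}\geq\varepsilon\}$. Let $y$ be normal coordinates on $\partial\Omega$ at $x_0$, and let $\mathscr{E}=\{y:\frac12\mathrm{Hess}_{x_0}\beta(y,y)<1\}$. Then, for all $f\in\mathscr{C}^\infty_c(\mathscr{E})$,
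\[
\big\langle\mu,f(y/\sqrt\varepsilon)\big\rangle=\pm\frac{\Lambda}{d_0}\Big(\frac1{|\mathscr{E}|}\int_{\mathscr{E}}f+\Oh\big(\Lambda^{-\frac12}+\varepsilon^{\frac12}\big)\Big)\,,
\]
where $\pm$ is the sign of $\B(x_0)\cdot\n(x_0)$.
\end{corollary}

The superconducting spot thus contains about $\Lambda/d_0$ vortices, counted with degree. Since $d_0$ is the eigenvalue spacing in \eqref{eq.AAHR}, this amounts to one vortex per unstable mode of the normal state.

\begin{remark}
We do not prove that the zeros are isolated or that they form a lattice. Uniform fields do not satisfy Assumption \ref{hyp}. For them we obtain Theorem \ref{thm.sheath} only, which does not cover the limit $b\to\Theta_0$.
\end{remark}

\subsection{Plan and strategy of the proofs}
By the Stokes formula, the vorticity and the flux differ by the circulation of $v$. The issue is to bound $v$, whose definition involves dividing by $\psi$. We do so by showing that all blow-up limits of $\psi/\|\psi\|_\infty$ at points of $\Sigma$ vanish to finite order. The use of compactness and finite vanishing order is classical for nodal sets, see \cite{HS89}.

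Section \ref{sec.2} constructs these limits and shows that a non-zero limit has finite order on the boundary. One must then exclude the zero limit. Near $H_{C_3}$ this requires matching upper and lower bounds on a small function, and the errors must not exceed the spectral gap.

Section \ref{sec.3} reaches this accuracy with the main idea of \cite{AAHR}, which has a two-dimensional antecedent in \cite{MRVN}. One chooses coordinates in which the normal component of the field is constant, and then makes a Grushin reduction onto the ground state of the Lu--Pan operator. On this level, the first correction to the operator is an affine function of the guiding center, with slope $\nabla\beta$. We need only one step of the reduction, but we need it at every point of the spot and in $L^1$, so that it can be tested against bounded solutions.

Section \ref{sec.4} proves the two bounds. The upper bound comes from projecting the nonlinear equation on the Lu--Pan level. This follows the scheme used by Fournais and Helffer \cite{FH10} with the lowest Landau level near the second critical field. The lower bound comes from stability.

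In Section \ref{sec.5}, a complex Rolle inequality in the spirit of \cite{Voorhoeve,KY96} turns finite vanishing order into a bound on $v$.

\section{Blow-up at the magnetic length and consequences}\label{sec.2}

From now on $b_1$ is fixed, larger than $\beta_{\min}+1$ without loss of generality, and $\hbar$ is small. Constants do not depend on $\hbar$, on the solution, or on the base point. We omit the index of sequences.

\subsection{A priori estimates}
Let $\Omega_\hbar=\hbar^{-1}\Omega$ and $\F_\hbar(X)=\hbar^{-1}\F(\hbar X)$.

\begin{definition}
A \emph{normalized solution} consists of $b\in[0,b_1]$, $M\in[0,1]$, a function $\phi\in H^1(\Omega_\hbar)$ with $|\phi|\leq1$, and a divergence free $\ba\in\dot H^1(\R^3,\R^3)$, such that, with $P=-i\nabla-\F_\hbar-\ba$,
\begin{equation}\label{eq.norm}
P^2\phi+bM^2|\phi|^2\phi=b\phi\,,\qquad\n\cdot P\phi|_{\partial\Omega_\hbar}=0\,,\qquad-\Delta\ba=\hbar^2M^2\Re(\overline\phi P\phi)\mathbf{1}_{\Omega_\hbar}\,.
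\end{equation}
\end{definition}

A solution of \eqref{eq.GL} gives a normalized solution for any positive $M\in[\|\psi\|_\infty,1]$, by setting $M\phi(X)=\psi(\hbar X)$ and $\ba(X)=\hbar^{-1}(\A-\F)(\hbar X)$. If it is stable, then, because $(\Re\overline\psi\varphi)^2\leq|\psi|^2|\varphi|^2$,
\begin{equation}\label{eq.stab}
\int_{\Omega_\hbar}\big(|P\varphi|^2-b|\varphi|^2+3bM^2|\phi|^2|\varphi|^2\big)\geq0\qquad\text{for all }\varphi\in H^1(\Omega_\hbar)\,.
\end{equation}
A ground state of the linear problem also gives a normalized solution, with $M=0$, $\ba=0$ and $b=\hbar^2\lambda_1(\hbar^{-2})$.

\begin{lemma}\label{lem.apriori}
For $X_0\in\overline{\Omega_\hbar}$, let $\tilde\phi=e^{-i(\F_\hbar+\ba)(X_0)\cdot(X-X_0)}\phi$. For all $k$ and $R$, the functions $\tilde\phi$ and $\ba-\ba(X_0)$ are uniformly bounded in $\mathscr{C}^k(\overline{\Omega_\hbar}\cap B(X_0,R))$. Moreover,
\begin{equation}\label{eq.apriori}
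\|P\phi\|_\infty\leq C\,,\qquad\|\nabla\ba\|_\infty\leq C\hbar M^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{eq.norm} gives $\|P\phi\|_2^2\leq b|\Omega_\hbar|\leq C\hbar^{-3}$. By the last equation and the Sobolev inequality,
\[
\|\nabla\ba\|_6+\|\nabla^2\ba\|_2\leq C\|\Delta\ba\|_2\leq C\hbar^{\frac12}\,.
\]
Hence $\mathcal{A}=\F_\hbar+\ba-(\F_\hbar+\ba)(X_0)$ is bounded in $H^2(B(X_0,R))$ for every $R$. We have
\[
-\Delta\tilde\phi=-2i\mathcal{A}\cdot\nabla\tilde\phi+\big(b-bM^2|\tilde\phi|^2-|\mathcal{A}|^2-i\operatorname{div}\F_\hbar\big)\tilde\phi\,,\qquad\partial_\n\tilde\phi=i(\mathcal{A}\cdot\n)\tilde\phi\,.
\]
The Caccioppoli inequality bounds $\tilde\phi$ locally in $H^1$. Regularity for the Neumann problem then bounds it locally in $H^2$.

Suppose that $\tilde\phi$ and $\mathcal{A}$ are locally bounded in $H^{k+1}(\Omega_\hbar)$, with $k\geq1$. Then $\Re(\overline\phi P\phi)$ and $\Delta\tilde\phi$ are locally bounded in $H^k(\Omega_\hbar)$, and $\mathcal{A}\tilde\phi$ in $H^{k+1}(\Omega_\hbar)$. Regularity for the transmission problem (for $\ba$) and for the Neumann problem (for $\tilde\phi$) gives local bounds in $H^{k+2}(\Omega_\hbar)$, see \cite[Chapter 4]{McLean}. The constants are uniform because $\partial\Omega_\hbar$ is locally a graph with bounded derivatives. By induction we get the $\mathscr{C}^k$ bounds, and in particular the bound on $P\phi$.

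Finally, $\ba$ is the Newtonian potential of $-\Delta\ba$. Therefore
\[
|\nabla\ba(X)|\leq C\hbar^2M^2\int_{\Omega_\hbar}|X-X'|^{-2}\dd X'\leq C\hbar M^2\,.\qedhere
\]
\end{proof}

\subsection{Coordinates near the boundary}\label{sec.charts}
For each $x\in\partial\Omega$, choose a chart $\gamma_x$ of $\partial\Omega$ with $\gamma_x(0)=x$ and $\dd\gamma_x(0)$ isometric. We take these charts on a fixed disc, with derivatives bounded uniformly in $x$. With $y=(y_1,y_2)=(r,s)$, let
\[
\Gamma_x(y,t)=\gamma_x(y)-t\,\n(\gamma_x(y))\,.
\]
The Euclidean metric becomes $G=\mathrm{diag}(g,1)$, with $G(0)=\mathrm{Id}$. The magnetic $2$-form $\dd(\F\cdot\dd x)$ becomes
\[
\omega=\omega_\perp\,\dd r\wedge\dd s+\dd t\wedge(c_1\dd r+c_2\dd s)\,.
\]
We take the $s$ axis along the tangential part of $\B(x)$. We orient both axes so that $\omega_\perp(0)=B_\perp(x)$ and $(c_1,c_2)(0)=(B_\parallel(x),0)$. Since $\omega$ is closed, it has the primitive
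\begin{equation}\label{eq.gauge}
\mathsf{A}=-\Big(\int_0^s\omega_\perp(r,s',0)\dd s'\Big)\dd r+\sum_{j=1}^2\Big(\int_0^tc_j(y,t')\dd t'\Big)\dd y_j\,.
\end{equation}

We use the dilated chart $Y=(y,t)\mapsto\hbar^{-1}\Gamma_x(\hbar Y)$ of $\Omega_\hbar$. There the metric is $G(\hbar Y)$, and $\F_\hbar$ is gauge equivalent to
\[
\mathsf{A}_\hbar(Y)=\hbar^{-1}\mathsf{A}(\hbar Y)=(B_\parallel t-B_\perp s)\dd r+\Oh(\hbar|Y|^2)\,.
\]
We replace $\ba$ by its Poincar\'e gauge $\mathsf{a}$ centered at $Y=0$. By Lemma \ref{lem.apriori} and interpolation,
\begin{equation}\label{eq.a}
|\mathsf{a}(Y)|\leq C\hbar M^2|Y|\,,\qquad\mathsf{a}\to0\ \text{ in }\mathscr{C}^\infty_{\mathrm{loc}}\,.
\end{equation}
Let $\phi_x$ denote $\phi$ in this chart and in the gauge $\mathsf{A}_\hbar+\mathsf{a}$. This gauge differs from that of Lemma \ref{lem.apriori} by a phase whose gradient is bounded in $\mathscr{C}^\infty_{\mathrm{loc}}$. The Ascoli theorem now gives the following.

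\begin{proposition}\label{prop.blow}
Consider a sequence of normalized solutions with $\hbar\to0$, and points $x\in\partial\Omega$. Along a subsequence, $(x,b,M)\to(x_*,b_*,M_*)$ and $\phi_x\to\phi_*$ in $\mathscr{C}^\infty_{\mathrm{loc}}(\overline{\R^3_+})$, where $|\phi_*|\leq1$ and
\begin{equation}\label{eq.limit}
\Lf_{x_*}\phi_*+b_*M_*^2|\phi_*|^2\phi_*=b_*\phi_*\,,\qquad\partial_t\phi_*|_{t=0}=0\,.
\end{equation}
If instead we center at points whose distance to $\partial\Omega_\hbar$ tends to infinity, the limit solves the same equation on $\R^3$. The operator is then the Laplacian with a constant field $\B(x_*)$, $x_*\in\overline\Omega$, whose spectrum starts at $\|\B(x_*)\|$.
\end{proposition}

We call $\phi_*$ a \emph{blow-up limit}.

\subsection{Two properties of the limits}
For $\eta\in(0,1]$, let $w_\eta(Y)=\langle\eta Y\rangle^{-4}$. This weight is integrable and satisfies $|\nabla w_\eta|\leq4\eta w_\eta$.

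\begin{lemma}\label{lem.Liouville}
Let $\Lf$ be one of the operators of Proposition \ref{prop.blow}, and $\sigma=\inf\mathrm{sp}(\Lf)$. Let $\phi\not\equiv0$ be a bounded smooth solution of $\Lf\phi+m|\phi|^2\phi=b\phi$, with $m\geq0$, and with the Neumann condition in the case of $\R^3_+$. Then $b\geq\sigma$, and $b>\sigma$ if $m>0$.
\end{lemma}

\begin{proof}
Let $q$ be the quadratic form of $\Lf$. For real $w\in\mathscr{C}_c^\infty(\R^3)$, testing the equation with $w^2\phi$ gives
\begin{equation}\label{eq.IMS}
q(w\phi)-b\|w\phi\|^2+m\int w^2|\phi|^4=\int|\nabla w|^2|\phi|^2\,.
\end{equation}
Let $\chi\in\mathscr{C}_c^\infty(\R^3,[0,1])$ be equal to $1$ near $0$. Take $w=w_\eta\chi(\cdot/R)$ and let $R\to\infty$. We get $\sigma-b\leq16\eta^2$ for all $\eta$, so $b\geq\sigma$.

Suppose that $b=\sigma$ and $m>0$, and take $w=\chi(\cdot/R)^2$. Then $|\nabla w|^2\leq CR^{-2}w$, and
\[
m\int w^2|\phi|^4\leq CR^{-2}R^{\frac32}\Big(\int w^2|\phi|^4\Big)^{\frac12}\,.
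\]
Letting $R\to\infty$ gives $\phi\equiv0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.finite}
Let $\phi_*\not\equiv0$ be a smooth solution of \eqref{eq.limit}. Then the Taylor series of $\phi_*(\cdot,0)$ is non-zero at every point of $\R^2$.
\end{lemma}

\begin{proof}
Suppose that it is zero at $y_0$. The equation expresses $\partial_t^2\phi_*$ as a tangential differential operator with smooth coefficients applied to $\phi_*$. Since $\partial_t\phi_*(\cdot,0)=0$, an induction on the number of normal derivatives shows that all derivatives of $\phi_*$ vanish at $(y_0,0)$.

The even extension $u$ of $\phi_*$ across $\{t=0\}$ is of class $\mathscr{C}^2$. It satisfies $|\Delta u|\leq C(|u|+|\nabla u|)$ on each ball. By Aronszajn's theorem \cite{Aronszajn}, such a function cannot vanish to infinite order at a point unless it is identically zero.
\end{proof}

\section{Reduction to the Lu--Pan level}\label{sec.3}

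In this section Assumption \ref{hyp} holds. It implies $0<\theta(x_0)<\frac\pi2$. We fix a small compact neighborhood $\mathcal{V}$ of $x_0$ in $\partial\Omega$ on which $0<\theta<\frac\pi2$, and we let $x\in\mathcal{V}$. We write $\mathscr{S}$ for the Schwartz class, up to the boundary when there is one.

\subsection{The level and its projection}
Let $U_x$ be the Fourier transform $r\mapsto\xi$, followed by the change of variable $z=s+\xi/B_\perp$. It is unitary from $L^2(\R^3_+)$ to $L^2(\R_\xi)\otimes L^2(\R^2_+)$. It turns $\Lf_x$ into $\mathrm{Id}\otimes\mathcal{L}_x$, where
\[
\mathcal{L}_x=D_z^2+D_t^2+(B_\parallel t-B_\perp z)^2
\]
is the Lu--Pan operator. We use the following known facts, see \cite{HM02} and \cite[Proposition 4.4 and Lemma 4.5]{AAHR}.
\begin{enumerate}[---]
\item The number $\beta(x)$ is a simple isolated eigenvalue of $\mathcal{L}_x$.
\item Its positive normalized eigenfunction $u_x$ belongs to $\mathscr{S}$ and depends smoothly on $x$.
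\item The reduced resolvent of $\mathcal{L}_x$ at $\beta(x)$ maps $\mathscr{S}$ continuously into $\mathscr{S}$, uniformly in $x\in\mathcal{V}$.
\end{enumerate}

For $\varrho\in\mathscr{S}(\R)$, let $\Phi_x=U_x^{-1}(\varrho\otimes u_x)\in\mathscr{S}$. The orthogonal projection $\Pi_x$ on $\ker(\Lf_x-\beta(x))$ has the kernel
\[
\Pi_x(Y,Y')=\frac1{2\pi}\int_\R e^{i\xi(r-r')}u_x(s+\xi/B_\perp,t)\,u_x(s'+\xi/B_\perp,t')\,\dd\xi\,.
\]
Each function $\Pi_x(\cdot,Y')$ is of the form $\Phi_x$. Integrations by parts give $|\Pi_x(Y,Y')|\leq C_N\langle Y-Y'\rangle^{-N}$ for all $N$. Hence $\Pi_x$ also acts as a projection on $L^\infty$.

\begin{lemma}\label{lem.level}
Let $\phi$ be a bounded smooth solution of $\Lf_x\phi=\beta(x)\phi$ with $\partial_t\phi|_{t=0}=0$. Then $\phi=\Pi_x\phi$. If moreover $\Pi_x\big(\tau\phi+(1-\tau)|\phi|^2\phi\big)=0$ for some $\tau\in[0,1]$, then $\phi\equiv0$.
\end{lemma}

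\begin{proof}
Write $\Pi=\Pi_x$ and $w=w_\eta$. The Peetre inequality gives
\[
|w(Y)-w(Y')|\leq C\eta\langle Y-Y'\rangle^5\min(w(Y),w(Y'))\,.
\]
The kernel of the commutator therefore satisfies
\begin{equation}\label{eq.comm}
|[\Pi,w](Y,Y')|\leq C\eta\langle Y-Y'\rangle^{-4}\min(w(Y),w(Y'))\,.
\end{equation}

The function $f=\phi-\Pi\phi$ is a bounded solution of the same linear problem, and $\Pi f=0$. By \eqref{eq.comm} and the Young inequality,
\[
\|\Pi(wf)\|=\|[\Pi,w]f\|\leq C\eta\|wf\|\,.
\]
The spectral gap gives $\Lf_x-\beta(x)\geq c(1-\Pi)$ for some $c>0$. With \eqref{eq.IMS} and the same truncation as before, this yields
\[
c\|(1-\Pi)(wf)\|^2\leq16\eta^2\|wf\|^2\,.
\]
For small $\eta$, these two estimates force $f=0$.

Now let $F=\tau\phi+(1-\tau)|\phi|^2\phi$ and $e=F\overline\phi\geq0$. Using $\Pi F=0$ and $\Pi\phi=\phi$, we get
\[
0=\langle F,\Pi(w\phi)\rangle=\int we+\langle F,[\Pi,w]\phi\rangle\,.
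\]
Since $|F|$ is an increasing function of $|\phi|$, we have $|F(Y)||\phi(Y')|\leq e(Y)+e(Y')$. Then \eqref{eq.comm} gives $\int we\leq C\eta\int we$. Thus $e=0$, and $\phi\equiv0$.
\end{proof}

\subsection{Straightening the normal component}
We now specify the charts of Section \ref{sec.charts} for $x\in\mathcal{V}$. We start from charts depending smoothly on $x$. As in \cite[Lemma 2.10]{AAHR}, we replace $r$ by
\[
B_\perp(x)^{-1}\int_0^r\omega_\perp(r',s,0)\,\dd r'\,.
\]
This change of variable is tangent to the identity at $0$. In the new chart,
\begin{equation}\label{eq.straight}
\omega_\perp(y,0)=B_\perp(x)\qquad\text{for all }y\,.
\end{equation}

Let $\pi_1=D_r+B_\perp s$ and $\pi_2=D_s$. By \eqref{eq.gauge} and \eqref{eq.straight}, the operator $(-i\nabla-\F_\hbar)^2$ becomes
\[
\mathscr{H}=|g|^{-\frac12}\Big(\sum_{j,k=1}^2(\pi_j-tm_j)|g|^{\frac12}g^{jk}(\pi_k-tm_k)+D_t|g|^{\frac12}D_t\Big)\,.
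\]
Here $m_j(y,t)=\int_0^1c_j(y,\tau t)\dd\tau$, and the functions $g$ and $m_j$ are evaluated at $\hbar Y$. The boundary condition is $\partial_t=0$. The scalar product, with weight $|g(\hbar Y)|^{\frac12}$, is denoted by $\langle\cdot,\cdot\rangle_\hbar$.

Freezing the coefficients at $(y^0,0)$ gives
\[
\Lf_x(y^0)=\sum_{j,k=1}^2g^{jk}(y^0,0)\big(\pi_j-tc_j(y^0,0)\big)\big(\pi_k-tc_k(y^0,0)\big)+D_t^2\,.
\]
Thanks to \eqref{eq.straight}, this is the half-space Laplacian with constant metric $G(y^0,0)$ and constant field $\omega(y^0,0)$. Consequently,
\begin{equation}\label{eq.frozen}
\inf\mathrm{sp}\,\Lf_x(y^0)=\beta(\gamma_x(y^0))\,.
\end{equation}
We move the coefficients of $\mathscr{H}$ to the left and apply the Taylor formula:
\begin{equation}\label{eq.expansion}
\mathscr{H}=\Lf_x+\hbar\Lf^1_x+\hbar^2\mathscr{R}\,,\qquad\Lf^1_x=rK_1+sK_2+K_0\,.
\end{equation}
Here $K_j=\partial_{y^0_j}\Lf_x(y^0)|_{y^0=0}$ for $j=1,2$. The operators $K_0,K_1,K_2$ are polynomials in $\pi_1,\pi_2,t,D_t$, whose coefficients are independent of $Y$ and smooth in $x$. The remainder $\mathscr{R}$ is a differential operator of order two. Its coefficients are $\Oh(\langle Y\rangle^N)$ in the chart, for some fixed $N$.

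The guiding center operators are
\[
\mathsf{C}_1=r+\pi_2/B_\perp\,,\qquad\mathsf{C}_2=s-\pi_1/B_\perp\,.
\]

\begin{proposition}\label{prop.first}
There is a smooth real function $p$ on $\mathcal{V}$ such that, for all $\varrho\in\mathscr{S}(\R)$,
\[
\Pi_x\Lf^1_x\Phi_x=\Big(p(x)+\sum_{j=1}^2\partial_j(\beta\circ\gamma_x)(0)\,\mathsf{C}_j\Big)\Phi_x\,.
\]
\end{proposition}

\begin{proof}
The transform $U_x$ sends $\pi_1,\pi_2,\mathsf{C}_1,\mathsf{C}_2$ to $B_\perp z$, $D_z$, $-D_\xi$, $-\xi/B_\perp$, respectively. So the $\mathsf{C}_j$ act on the first factor of $L^2(\R)\otimes L^2(\R^2_+)$, and polynomials in $\pi_1,\pi_2,t,D_t$ act on the second. We have
\[
\Lf^1_x=\mathsf{C}_1K_1+\mathsf{C}_2K_2+K\,,\qquad K=K_0-B_\perp^{-1}(\pi_2K_1-\pi_1K_2)\,.
\]
Setting $p(x)=\langle Ku_x,u_x\rangle$, which is smooth in $x$, we get
\[
\Pi_x\Lf^1_x\Phi_x=\Big(p(x)+\sum_{j=1}^2\langle K_ju_x,u_x\rangle\mathsf{C}_j\Big)\Phi_x\,.
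\]
By \eqref{eq.frozen}, the smooth function $y^0\mapsto\langle\Lf_x(y^0)u_x,u_x\rangle-\beta(\gamma_x(y^0))$ is non-negative, and it vanishes at $0$. Its gradient at $0$ is therefore zero, that is, $\langle K_ju_x,u_x\rangle=\partial_j(\beta\circ\gamma_x)(0)$.

It remains to check that $p$ is real. Let $\chi$ be a cutoff function supported in the undilated chart, equal to $1$ near $0$, with $\partial_t\chi|_{t=0}=0$. For $\Psi=\chi(\hbar\,\cdot)\Phi_x$, the number $\langle\mathscr{H}\Psi,\Psi\rangle_\hbar$ is real. The coefficient of $\hbar$ in its expansion is
\[
\langle\Lf^1_x\Phi_x,\Phi_x\rangle+\beta(x)\int\ell\,|\Phi_x|^2\,,
\]
where $\ell$ is the linear part of $|g|^{\frac12}$. So $\langle\Lf^1_x\Phi_x,\Phi_x\rangle$ is real. Since the $\mathsf{C}_j$ are symmetric, $p(x)$ is real.
\end{proof}

\subsection{Test functions}
We set
\[
W(x)=\beta(x)-\beta_{\min}\quad(x\in\partial\Omega)\,,\qquad\lambda_\hbar=\beta_{\min}+\hbar p(x_0)\,.
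\]
Given a normalized solution, let $\mathcal{Q}(\varphi,\varphi')=\int P\varphi\cdot\overline{P\varphi'}$, written in the chart and gauge at $x$.

\begin{proposition}\label{prop.test}
Let $\varrho\in\mathscr{S}(\R)$. There are smooth functions $\Phi^\hbar_x$, compactly supported in the dilated chart, such that $\Phi^\hbar_x=\Phi_x+\Oh(\hbar)$ in $\mathscr{S}$ and
\begin{equation}\label{eq.test}
\mathcal{Q}(\varphi,\Phi_x^\hbar)=(\lambda_\hbar+W(x))\langle\varphi,\Phi_x^\hbar\rangle_\hbar+\Oh\big(\hbar\sqrt{W(x)}+\hbar^2+\hbar M^2\big)\,.
\end{equation}
This is uniform with respect to $x\in\mathcal{V}$, to the normalized solution, and to $\varphi$ such that $\|\varphi\|_\infty+\|P\varphi\|_\infty$ stays bounded.
\end{proposition}

\begin{proof}
With $\chi$ as in the previous proof, let
\[
\Phi^1_x=-(\Lf_x-\beta(x))^{-1}(1-\Pi_x)\Lf^1_x\Phi_x\,,\qquad\Phi_x^\hbar=\chi(\hbar\,\cdot)\big(\Phi_x+\hbar\Phi^1_x\big)\,.
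\]
The function $U_x\Lf^1_x\Phi_x$ is a finite sum of tensor products of Schwartz functions. So $\Phi^1_x$ is bounded in $\mathscr{S}$, and it satisfies the Neumann condition. We have
\[
\big(\Lf_x+\hbar\Lf_x^1-\beta(x)-\hbar p(x)\big)(\Phi_x+\hbar\Phi_x^1)=\hbar\big(\Pi_x\Lf^1_x-p(x)\big)\Phi_x+\hbar^2\big(\Lf^1_x-p(x)\big)\Phi_x^1\,.
\]
The minimum of $\beta$ is non-degenerate, so $|\nabla\beta(x)|+|p(x)-p(x_0)|\leq C\sqrt{W(x)}$ on $\mathcal{V}$. The cutoff only produces terms that are $\Oh(\hbar^\infty)$. Proposition \ref{prop.first} and \eqref{eq.expansion} thus give
\begin{equation}\label{eq.L1}
\big\|(\mathscr{H}-\lambda_\hbar-W(x))\Phi_x^\hbar\big\|_{L^1}\leq C\big(\hbar\sqrt{W(x)}+\hbar^2\big)\,.
\end{equation}

In the chart, $P=P_0-\mathsf{a}$ with $P_0=-i\dd-\mathsf{A}_\hbar$. Since $\Phi^\hbar_x$ satisfies the Neumann condition, an integration by parts gives
\[
\mathcal{Q}(\varphi,\Phi^\hbar_x)=\langle\varphi,\mathscr{H}\Phi_x^\hbar\rangle_\hbar-\langle P\varphi,\mathsf{a}\Phi^\hbar_x\rangle_\hbar-\langle\mathsf{a}\varphi,P_0\Phi^\hbar_x\rangle_\hbar\,.
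\]
The last two terms are $\Oh(\hbar M^2)$ by \eqref{eq.a}, and \eqref{eq.L1} handles the first.
\end{proof}

\section{The size of the order parameter}\label{sec.4}

\subsection{Upper bound}
In this subsection Assumption \ref{hyp} holds.

\begin{lemma}\label{lem.rigid}
Consider a sequence of normalized solutions with $\hbar\to0$ and $\limsup b\leq\beta_{\min}$, and points $x\in\partial\Omega$. Let $E=W(x)+\lambda_\hbar-b$ and $N=E_++M^2$. If
\begin{equation}\label{eq.small}
E_-+\hbar^2+\hbar\sqrt{W(x)}=o(N)\,,
\end{equation}
then every blow-up limit at $x$ is identically zero.
\end{lemma}

\begin{proof}
Let $\phi_*\not\equiv0$ be a blow-up limit. By Lemma \ref{lem.Liouville}, we have $\beta(x_*)\leq b_*\leq\beta_{\min}$. Hence $x_*=x_0$ and $b_*=\beta_{\min}$. The same lemma then gives $M_*=0$, so that $\Lf_{x_0}\phi_*=\beta_{\min}\phi_*$.

We test \eqref{eq.norm} with $\Phi^\hbar_x$. By \eqref{eq.apriori}, we may use \eqref{eq.test} with $\varphi=\phi_x$. This gives
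\[
E\langle\phi_x,\Phi_x^\hbar\rangle_\hbar+bM^2\langle|\phi_x|^2\phi_x,\Phi_x^\hbar\rangle_\hbar=\Oh\big(\hbar\sqrt{W(x)}+\hbar^2+\hbar M^2\big)=o(N)\,.
\]
We divide by $E_++bM^2$, which is comparable to $N$. Along a subsequence, $E_+/(E_++bM^2)$ tends to some $\tau\in[0,1]$. By \eqref{eq.small} and dominated convergence,
\[
\big\langle\tau\phi_*+(1-\tau)|\phi_*|^2\phi_*,\Phi_{x_0}\big\rangle=0\qquad\text{for all }\varrho\in\mathscr{S}(\R)\,.
\]
Choosing $\Phi_{x_0}=\Pi_{x_0}(\cdot,Y')$ for each $Y'$, we see that Lemma \ref{lem.level} applies. So $\phi_*\equiv0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop.upper}
There exist $C,\hbar_0>0$ such that, for $\hbar\leq\hbar_0$, every normalized solution with $\|\phi\|_\infty=1$ satisfies
\[
M^2+(\lambda_\hbar-b)_+\leq C\big((b-\lambda_\hbar)_++\hbar^2\big)\,.
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence with $\hbar\to0$ along which
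\[
(b-\lambda_\hbar)_++\hbar^2=o(T)\,,\qquad T=M^2+(\lambda_\hbar-b)_+\,.
\]
Since $T$ is bounded, $\limsup b\leq\beta_{\min}$. Let $X$ be a point where $|\phi|=1$.

If $\mathrm{dist}(X,\partial\Omega_\hbar)\to\infty$ along a subsequence, we obtain a non-zero blow-up limit on $\R^3$ with $b_*<B_{\min}$. This contradicts Lemma \ref{lem.Liouville}.

So this distance is bounded. Let $x\in\partial\Omega$ be the point closest to $\hbar X$. The blow-up limits at $x$ are non-zero. On the other hand, $E_-\leq(b-\lambda_\hbar)_+$ and, eventually,
\[
N\geq W(x)+T-(b-\lambda_\hbar)_+\geq W(x)+T/2\,.
\]
Thus $E_-+\hbar^2=o(N)$ and $\hbar\sqrt{W(x)}\leq\hbar\sqrt N=o(N)$. This contradicts Lemma \ref{lem.rigid}.
\end{proof}

\begin{corollary}\label{cor.upper}
For small $\hbar$, we have
\begin{equation}\label{eq.eps}
\varepsilon=b-\lambda_\hbar+\Oh(\hbar^2)\,.
\end{equation}
Every solution of \eqref{eq.GL} with $b\leq b_1$ and $\Lambda\geq1$ satisfies $\|\psi\|_\infty^2\leq C\varepsilon$.
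\end{corollary}

\begin{proof}
Apply \eqref{eq.test} with $x=x_0$, $M=0$, $\ba=0$ and $\varphi=\Phi^\hbar_{x_0}$. The min-max principle gives $\hbar^2\lambda_1(\hbar^{-2})\leq\lambda_\hbar+C\hbar^2$. Proposition \ref{prop.upper}, applied to a ground state, gives $\hbar^2\lambda_1(\hbar^{-2})\geq\lambda_\hbar-C\hbar^2$. Since $\varepsilon=b-\hbar^2\lambda_1(\hbar^{-2})$, this proves \eqref{eq.eps}.

If $\psi\not\equiv0$, apply Proposition \ref{prop.upper} with $M=\|\psi\|_\infty$. The bound follows from \eqref{eq.eps} and $\hbar^2\leq\varepsilon$.
\end{proof}

\subsection{Lower bound}
This is the only place where stability is used.

\begin{proposition}\label{prop.lower}
Let $\delta\in(0,1)$. Consider a sequence of stable solutions with $\kappa\to\infty$ and $b\leq b_1$, and points $x\in\partial\Omega$.
\begin{enumerate}[\rm(a)]
\item If $\beta(x)\leq b-\delta$ and we choose $M=1$, then no blow-up limit at $x$ is identically zero.
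\item Under Assumption \ref{hyp}, there exist $\Lambda_0\geq1$ and $c>0$, independent of the sequence, with the following property. If $\Lambda\geq\Lambda_0$, $\varepsilon\to0$ and $W(x)\leq(1-\delta)\varepsilon$, then eventually $\|\psi\|^2_\infty\geq c\varepsilon$. With $M=\|\psi\|_\infty$, no blow-up limit at $x$ is identically zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $\hbar^2=b/\kappa^2\to0$.

(a) Since $\beta(x_*)<b_*$, there is $\varphi\in\mathscr{C}_c^\infty(\overline{\R^3_+})$ with $q(\varphi)<b_*\|\varphi\|^2$, where $q$ is the form of $\Lf_{x_*}$. We transport $\varphi$ by the chart and gauge at $x$, and pass to the limit in \eqref{eq.stab}. This gives
\[
3b_*\int|\phi_*|^2|\varphi|^2\geq b_*\|\varphi\|^2-q(\varphi)>0\,.
\]

(b) If $\psi\equiv0$, then $\A=\F$ and stability gives $\Lambda\leq0$. So $M=\|\psi\|_\infty>0$, and $M^2\leq C\varepsilon$ by Corollary \ref{cor.upper}. We also have $x\to x_0$.

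Fix $\varrho$ with $\|\varrho\|_2=1$, so that $\langle\Phi_x^\hbar,\Phi_x^\hbar\rangle_\hbar=1+\Oh(\hbar)$. Take $\varphi=\Phi_x^\hbar$ in \eqref{eq.stab} and in \eqref{eq.test}. With \eqref{eq.eps} and $\hbar^2=\varepsilon/\Lambda$, we obtain
\begin{align*}
3bM^2\langle|\phi_x|^2\Phi^\hbar_x,\Phi_x^\hbar\rangle_\hbar&\geq\varepsilon-W(x)-C\big(\hbar\sqrt\varepsilon+\hbar^2+\hbar\varepsilon\big)\\
&\geq\varepsilon\big(\delta-C\Lambda^{-\frac12}-C\hbar\big)\,.
\end{align*}
If $\Lambda_0$ is large enough, the right-hand side is eventually at least $\delta\varepsilon/2$. Since $|\phi_x|\leq1$, we get $M^2\geq c\varepsilon$. Since $M^2\leq C\varepsilon$, we also get $\int|\phi_*|^2|\Phi_{x_0}|^2>0$ for every blow-up limit.
\end{proof}

\section{Topological consequences}\label{sec.5}

\subsection{The phase of a function of finite order}
The next lemma is a form of the complex Rolle theorem, compare \cite{Voorhoeve,KY96}.

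\begin{lemma}\label{lem.Rolle}
Let $I$ be a compact interval, $k\geq0$, and $f\in\mathscr{C}^{k+1}(I,\C)$. If $f^{(k)}$ does not vanish, then $f$ has finitely many zeros and
\[
\int_{I\cap\{f\neq0\}}\Big|\Im\frac{f'}{f}\Big|\leq k\pi+\int_I\Big|\frac{f^{(k+1)}}{f^{(k)}}\Big|\,.
\]
\end{lemma}

\begin{proof}
The zeros of $f$ have order at most $k$, so they are isolated. For $u\in\mathscr{C}^1(I,\C)$, let $n_\alpha(u)$ be the number of zeros of $\Im(e^{-i\alpha}u)$. We apply the area formula to $\arg u:\{u\neq0\}\to\R/\pi\mathbb{Z}$, whose derivative is $\Im(u'/u)$. It gives
\[
\int_{\{u\neq0\}}\Big|\Im\frac{u'}{u}\Big|\leq\int_0^\pi n_\alpha(u)\,\dd\alpha\,,
\]
with equality when $u$ has no zero. By Rolle's theorem, $n_\alpha(f)\leq k+n_\alpha(f^{(k)})$. Integrating in $\alpha$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem.phase}
Let $f_n\to f$ in $\mathscr{C}^\infty_{\mathrm{loc}}(\R^2,\C)$, and assume that the Taylor series of $f$ is non-zero at every point. Let $K$ be compact. For large $n$, the set $K\cap\{f_n=0\}$ has measure zero, and $\int_K|\Im(\nabla f_n/f_n)|$ is bounded independently of $n$.
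\end{lemma}

\begin{proof}
Let $y_0\in K$, and let $Q$ be the first non-zero homogeneous Taylor polynomial of $f$ at $y_0$, of degree $k$. Choose independent vectors $e_1,e_2$ with $Q(e_j)\neq0$. Take a small parallelogram centered at $y_0$, with sides parallel to $e_1$ and $e_2$. On it, for large $n$,
\[
|\partial_{e_j}^kf_n|\geq c>0\,,\qquad|\partial^{k+1}_{e_j}f_n|\leq C\,,\qquad j=1,2\,.
\]
Apply Lemma \ref{lem.Rolle} on each segment parallel to $e_j$, and then the Fubini theorem. The zeros of $f_n$ in the parallelogram have measure zero, and $\Im(\partial_{e_j}f_n/f_n)$ is bounded in $L^1$ there. Finitely many such parallelograms cover $K$.
\end{proof}

\subsection{End of the proof of Theorems \ref{thm.sheath} and \ref{thm.main}}
We may assume $\delta<1$. We write $\Sigma_\delta$ for the set $\Sigma$ of either theorem.

\subsubsection{Property {\rm(i)} and the estimate \eqref{eq.size}}
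Suppose that (i) fails for every choice of $C$ and $\kappa_0$. In Theorem \ref{thm.main}, we take $\Lambda_0$ from Proposition \ref{prop.lower}. We obtain stable solutions with $\kappa\to\infty$ and points $x\in\Sigma_\delta$ such that either $Z\cap D(x,\hbar)$ has positive measure, or $\hbar^{-1}\int_{D(x,\hbar)}|v|\,\dd\sigma\to\infty$.

For Theorem \ref{thm.sheath}, Proposition \ref{prop.lower}(a) gives a non-zero blow-up limit at $x$. For Theorem \ref{thm.main}, we extract a subsequence along which $\varepsilon\to\varepsilon_*$. If $\varepsilon_*=0$, we use Proposition \ref{prop.lower}(b). If $\varepsilon_*>0$, then \eqref{eq.eps} gives $\beta(x)\leq b-\delta\varepsilon_*/2$ eventually, and we use (a) again. In all cases, $\phi_x$ tends to a non-zero solution of \eqref{eq.limit}.

In the dilated chart, $v$ is the restriction of $\Im(\dd\phi_x/\phi_x)-\mathsf{A}_\hbar-\mathsf{a}$ to $\{t=0\}$. Hence
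\[
\frac1\hbar\int_{D(x,\hbar)}|v|\,\dd\sigma\leq C+C\int_{|y|\leq2}\Big|\Im\frac{\nabla_y\phi_x}{\phi_x}(y,0)\Big|\,\dd y\,.
\]
By Lemmas \ref{lem.finite} and \ref{lem.phase}, the right-hand side is bounded and $Z\cap D(x,\hbar)$ has measure zero. This contradiction proves (i).

The upper bound in \eqref{eq.size} is Corollary \ref{cor.upper}. If the lower bound failed, we would have a sequence with $\|\psi\|_\infty^2=o(\varepsilon)$. The same two cases for $\varepsilon_*$, with $x=x_0$, contradict Proposition \ref{prop.lower}.

\subsubsection{Property {\rm(ii)}}
By the definition of $\mu$ and the Stokes formula,
\[
\langle\mu,f\rangle=\frac{\kappa H}{2\pi}\int_{\partial\Omega}f\,(\nabla\times\A)\cdot\n\,\dd\sigma-\frac1{2\pi}\int_{\partial\Omega}\dd f\wedge v\,.
\]
By \eqref{eq.apriori}, we have $|\nabla\times\A-\B|\leq C\hbar$. Replacing $\nabla\times\A$ by $\B$ thus costs at most $C\hbar^{-1}\|f\|_\infty|S_f|$.

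Take a maximal $\hbar$-separated family of points of $\operatorname{supp}f$. It has at most $C\hbar^{-2}|S_f|$ elements, and the discs of radius $\hbar$ centered at these points cover $\operatorname{supp}f$. By (i),
\[
\int_{\operatorname{supp}f}|v|\,\dd\sigma\leq C\hbar^{-1}|S_f|\,.
\]
This proves (ii).

\subsubsection{Property {\rm(iii)}}
We use (ii) with $\delta/2$ in place of $\delta$. Let $x\in\Sigma_\delta$ with $|\B(x)\cdot\n(x)|\geq\delta$, and let $R\geq1$.

After increasing $\kappa_0$ and $\Lambda_0$ in terms of $R$, we have $D(x,R\hbar)\subset\Sigma_{\delta/2}$. In Theorem \ref{thm.sheath}, this follows from the uniform continuity of $\beta$. The same argument applies in Theorem \ref{thm.main} when $\varepsilon$ is bounded below. When $\varepsilon$ is small, it follows from the Lipschitz continuity of $\sqrt W$ near $x_0$ and from $\hbar=\sqrt{\varepsilon/\Lambda}$. Increasing $\kappa_0$ and $\Lambda_0$ does not affect the constant in (ii).

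Choose $f\geq0$ supported in $D(x,R\hbar)$, equal to $1$ on $D(x,R\hbar/2)$, with $\|f\|_{\mathscr{C}^1}\leq C/(R\hbar)$. Then (ii) gives
\[
|\langle\mu,f\rangle|\geq c\delta R^2-CR\,,
\]
with $c$ and $C$ independent of $R$. We fix $R$ so that the right-hand side is positive. Since $\mu$ is supported in $Z$, the disc $D(x,R\hbar)$ contains a zero of $\psi$. \qed

\subsection{Proof of Corollary \ref{cor.count}}
We have $\hbar^2=\varepsilon/\Lambda\to0$ and, by \eqref{eq.eps}, $b\to\beta_{\min}$. So $\kappa\to\infty$ and Theorem \ref{thm.main} applies. Let $M=\|\psi\|_\infty$. Then $M^2$ is comparable to $\varepsilon$, and $\hbar^2=o(\varepsilon)$.

Consider points $x$ with $W(x)\geq\varepsilon$. In Lemma \ref{lem.rigid}, we have $E=W(x)-\varepsilon+\Oh(\hbar^2)$. Hence $E_-=\Oh(\hbar^2)$ and $W(x)+\varepsilon\leq CN$, so \eqref{eq.small} holds. Therefore $\phi_x(0)\to0$, which is the first assertion.

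For some $\delta>0$ depending on $f$, the function $f(y/\sqrt\varepsilon)$ is eventually supported in $\Sigma_\delta$. Its $\mathscr{C}^1$ norm is $\Oh(\varepsilon^{-\frac12})$, and the $\hbar$-neighborhood of its support has area $\Oh(\varepsilon)$. The error in (ii) is thus $\Oh(\hbar^{-1}\varepsilon^{\frac12})=\Oh(\Lambda^{\frac12})$. The main term equals
\[
\frac{\Lambda}{2\pi}\,\B(x_0)\cdot\n(x_0)\int_{\mathscr{E}}f+\Oh\big(\Lambda\varepsilon^{\frac12}\big)\,.
\]
Since $|\mathscr{E}|=2\pi(\det\mathrm{Hess}_{x_0}\beta)^{-\frac12}$, the formula follows from the definition of $d_0$. \qed

\end{document}
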